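\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tdist}{\widetilde{dist}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pa}{pa}

\allowdisplaybreaks

\title{Differentially Private All-Pairs Shortest Path Distances:\\ The Exponent $1/3$ Is Optimal in Polynomial Time}
\author{Claude}
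\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the release of all distances in a public $n$-vertex undirected graph whose edge weights are private. The best known $(\eps,\delta)$-differentially private (DP) algorithms have additive error about $n^{1/3}$, and the best known lower bound is about $n^{1/4}$. We close this gap for efficient algorithms: for every $\gamma>0$, no polynomial-time $(\eps,\delta)$-DP algorithm with $\delta\le \eps n^{-1/3}$ has error $n^{1/3-\gamma}/\eps$. The result holds under either of two standard cryptographic assumptions: the subexponential hardness of learning parity with noise, or the existence of polynomial-stretch pseudorandom generators in $\mathsf{NC}^0$.

Under the same assumptions, adding independent noise to the edges is nearly optimal among efficient algorithms for $r$-hop distances, for all polynomial $r\le n^{1/3}$. The proof is a recursive tracing attack in which the secret keys of each level are stored as shortest path distances of the level below.
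\end{abstract}

\section{Introduction}

Differential privacy (DP)~\cite{DMNS06} limits how much the output of an algorithm may depend on the data of any one person. In a road network, for example, the map is public but the travel times reflect the movements of individuals. Sealfon~\cite{Sealfon16} modeled this situation by a public undirected graph $G=(V,E)$ on $n$ vertices with a private vector $\bw$ of nonnegative edge weights. Two weight vectors are \emph{neighbors} if their $\ell_1$-distance is at most one. The \emph{all-pairs shortest path distances (APSD)} problem asks for a DP estimate $\tdist(s,t)$ of every distance $\dist_{\bw}(s,t)$. The output is \emph{$\alpha$-accurate} if all of these estimates have additive error at most $\alpha$.

Fix the privacy parameters for the moment. Sealfon obtained error $\tilde O(n)$ by perturbing each weight.\footnote{The notation $\tilde O$ and $\tilde\Omega$ hides powers of $\log n$ and $\log(1/\delta)$.} Ghazi, Kumar, Manurangsi, and Nelson~\cite{GKMN22} reduced the error to $\tilde O(\sqrt n)$ under $(\eps,\delta)$-DP, as did~\cite{CNX22,FLL22}. They also proved a lower bound of $\Omega(n^{1/6})$ and posed the problem of closing the gap. Both sides have since moved. Bodwin et al.~\cite{BDGHUW24} raised the lower bound to $\tilde\Omega(n^{1/4})$. Fan, Liu, and Zou~\cite{FLZ26} gave a polynomial-time algorithm with error $n^{1/3+o(1)}$ for \emph{single-edge neighbors}, which differ on only one edge. Tofighi Mohammadi and Ebrahimi~\cite{TE26} then obtained error $\tilde O(n^{1/3})$ for general neighbors.

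These lower bounds come from instances in which the shortest paths are public, so that the distances are linear queries. As observed in~\cite{GKMN22}, that method cannot pass $n^{1/4}$. Moreover, $1/4$ is the correct exponent when the paths are public~\cite{DGUW23} and when the graph is planar~\cite{FLZ26,TE26}. This leaves the following question:
\begin{quote}
{\sl Can an efficient private algorithm reach error $n^{1/4}$ on general graphs, or at least improve polynomially on $n^{1/3}$?}
\end{quote}

\subsection{Our Results}

We show that the answer is no, provided that at least one of two standard assumptions holds. The first is that learning parity with noise (LPN) is subexponentially hard. The second is that there is a pseudorandom generator of polynomial stretch and constant locality. They are stated as Assumptions~\ref{as:lpn} and~\ref{as:prg}.

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{as:lpn} or Assumption~\ref{as:prg} holds. For every $\gamma>0$ there is a sequence of connected $n$-vertex graphs $G_n$ with the following property. Let $\eps\in[1/n,1]$ and $\delta\le\eps n^{-1/3}$. For every efficient $(\eps,\delta)$-DP algorithm for APSD on $G_n$, there are weights on which it is $(n^{1/3-\gamma}/\eps)$-accurate with probability only $o(1)$.
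\end{theorem}

Under LPN, the same bound applies to algorithms that meet only the weaker privacy requirement of~\cite{FLZ26}.

\begin{theorem}\label{thm:single}
Under Assumption~\ref{as:lpn}, Theorem~\ref{thm:main} holds even for algorithms that accept only integer weights and are $(\eps,\delta)$-DP only for single-edge neighbors.
\end{theorem}

The upper bounds $n^{1/3+o(1)}/\eps$ of~\cite{FLZ26} and $\tilde O(n^{1/3}/\eps)$ of~\cite{TE26} therefore have the best exponent achievable in polynomial time.\footnote{The running time of the $(\eps,\delta)$-DP algorithm in~\cite{TE26} is counted in real arithmetic operations and calls to a linear programming solver.} Fan, Liu, and Zou asked how much error is caused by the paths themselves being private. For efficient algorithms on general graphs, the exponent rises from $1/4$ to $1/3$.

The \emph{$r$-hop distance} between two vertices is the least weight of a path between them with at most $r$ edges. Perturbing each weight releases all $r$-hop distances with error $O(r\log n/\eps)$~\cite{Sealfon16,GKMN22}. As a route to $n^{1/4}$, the authors of~\cite{TE26} asked whether $\tilde O(\sqrt r/\eps)$ is possible. We show that efficient algorithms cannot obtain any polynomial improvement.

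\begin{corollary}\label{cor:hop}
Suppose that Assumption~\ref{as:lpn} or Assumption~\ref{as:prg} holds. Fix $c\in(0,1/3]$ and $\gamma>0$, and let $r=\lfloor n^c\rfloor$, $\eps\in[1/r,1]$, and $\delta\le\eps/r$. No efficient $(\eps,\delta)$-DP algorithm releases all finite $r$-hop distances of $n$-vertex graphs with error $r^{1-\gamma}/\eps$ and constant success probability.
\end{corollary}

These lower bounds are computational. They do not restrict algorithms with unbounded running time.

\subsection{Technical Overview}

In this overview we ignore factors of the form $n^{\gamma}$ with $\gamma$ arbitrarily small. Our target error is $K$.

\paragraph{Tracing in a Graph.}
We begin with Ullman's argument~\cite{Ullman13} for counting queries. Each user holds a short secret key. Each query $q$ has a hidden bias $z_q$ and involves $K$ users. For each of them, it contains an encryption of a random sign with mean $z_q$. The answer is the sum of the decryptions, which is about $Kz_q$. An accurate output must be correlated with the signs, whereas an efficient algorithm that lacks a user's key cannot produce any correlation with that user's signs. When each user takes part in about $K^2$ queries, the correlation is strong enough to violate privacy.

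A shortest path can carry out a weak form of decryption. We represent a key as a set $X$ of parallel branches that have been made slightly shorter. A ciphertext is the set $S$ of branches that a given path is allowed to enter. The length of the path then reveals whether $X\cap S=\emptyset$. Each of our assumptions yields a secure encryption scheme in which this event is correlated with the message.

It remains to force each query along its own route. The usual method is to take a layered graph whose edges have slopes, with a cost that is convex in the slope, so that straight lines are shortest. The $K^2$ queries at a user need different incoming edges to carry their ciphertexts, and so they need $K^2$ slopes. A line with $K$ steps then needs layers of width $K^3$. This gives $n=K^4$, and we are back at $n^{1/4}$.

\paragraph{Keys Stored in Distances.}
To reach $n=K^3$, we let almost all steps use far fewer slopes. Write $K=k^L$ for a large constant $L$. A level-$j$ query passes through $k$ level-$j$ users. For $j\ge2$, the branches of such a user are entire level-$(j-1)$ queries, and the user's key is written into their biases. Only the keys of level $1$ are written directly on edges.

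Level $j$ has about $Kk^j$ slopes, and a full path takes $k^{L-j+1}$ steps at that level. Every level thus fits in width about $K^2$. Many long paths now share each short segment. They can still carry independent signs, because the segment holds only part of a key and each longer query has its own ciphertext.

\paragraph{Tracing Through the Levels.}
The difficulty is that users above level $1$ are not protected by DP. Their keys are spread over many edges, and a private algorithm can read any one of them. We therefore do not try to trace these users individually. Instead we follow a single number, the total correlation between the signs of a level and a vector of tests applied to the output.

Accuracy makes this number large at the top level. If we gradually erase the key of one user, that user's share of the correlation disappears. Integrating along the erasure expresses this share as a correlation with the signs of the level below, for new tests. So the total is the same at all levels, up to a negligible error. The new tests are obtained from the old ones through a sparse matrix with independent centered entries and $k$ entries in each row and column. Its operator norm is about $\sqrt k$, where the trivial bound is about $k$. This saving keeps the tests at level $1$ so small that DP forces the total correlation to be small.

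\subsection{Related Work}

The connection between traitor tracing~\cite{CFN94} and the hardness of private data release is due to Dwork et al.~\cite{DNRRV09}. The closest work to ours is that of Ullman~\cite{Ullman13}, who combined encryption with fingerprinting codes~\cite{BS98,Tardos08} and used local pseudorandom generators to simplify decryption. Fingerprinting was applied to unconditional DP lower bounds in~\cite{BUV14}. Our use of derivatives with respect to the bias follows the analysis in~\cite{DSSUV15}. The step from a parity or a local predicate to a correlated conjunction is familiar from hardness results in learning theory~\cite{Feldman12,DV21}.

Convex costs are a standard way to obtain unique shortest paths~\cite{CE06}. Long paths that share shorter segments appear in the hopset lower bound of Bodwin and Hoppenworth~\cite{BH23}, on which~\cite{BDGHUW24} builds. What is new here is the recursive storage of keys in distances, together with the argument that carries the correlation through the levels.

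An error bound of $\tilde O(n^{1/4})$ for general graphs was announced in the preprint~\cite{CZ24}, but the later papers~\cite{FLZ26,TE26} treat the problem as open. By Theorem~\ref{thm:main}, an efficient algorithm with that guarantee would refute both of our assumptions.

\section{Background}

We write $[k]=\{1,\dots,k\}$, and $\log$ is the natural logarithm. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the operator norm of a matrix. We write $\negl$ for a quantity of absolute value $n^{-\omega(1)}$. Throughout, $n$ is sufficiently large in terms of all fixed constants.

\begin{definition}[Differential Privacy]
An algorithm $\cA$ is \emph{$(\eps,\delta)$-DP} if $\Pr[\cA(\bw)\in\mathcal O]\le e^\eps\Pr[\cA(\bw')\in\mathcal O]+\delta$ for all neighbors $\bw,\bw'$ and all events $\mathcal O$.
\end{definition}

If $\bw$ and $\bw'$ are joined by a chain of at most $h$ neighboring steps, iterating the definition gives
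\begin{equation}\label{eq:group}
\Pr[\cA(\bw)\in\mathcal O]\le e^{h\eps}\Pr[\cA(\bw')\in\mathcal O]+he^{h\eps}\delta .
\end{equation}

We call an algorithm \emph{efficient} if, on rational weights with numerators and denominators at most $n^5$, it is computed by randomized circuits of size $n^{O(1)}$. This covers polynomial-time algorithms, including those given polynomial-size advice about the graph.

\subsection{Hardness Assumptions}

\begin{assumption}[Subexponential LPN]\label{as:lpn}
There is a constant $\nu\in(0,1/2)$ such that the following holds for every constant $C$ and all large $d$. Let $x\in\F_2^d$ be uniform. Consider $2^{C\sqrt d}$ samples $(a_i,\langle a_i,x\rangle\oplus\chi_i)$, with independent uniform $a_i\in\F_2^d$ and independent $\chi_i\sim\mathrm{Bernoulli}(\nu)$. No circuit of size $2^{C\sqrt d}$ distinguishes these samples from uniform ones with advantage greater than $2^{-C\sqrt d}$.
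\end{assumption}

This is the $2^{\omega(\sqrt d)}$-hardness of constant-noise LPN, used for example in~\cite{YZ16}. The best known attack takes time $2^{O(d/\log d)}$~\cite{BKW03}.

\begin{assumption}[Local Pseudorandom Generator]\label{as:prg}
There are constants $t_0$ and $c>1$ and maps $\{0,1\}^\kappa\to\{0,1\}^{\lceil\kappa^c\rceil}$, one for each $\kappa$, in which every output bit depends on at most $t_0$ input bits. Circuits of size polynomial in $\kappa$ distinguish the output on a uniform seed from a uniform string with advantage only $\kappa^{-\omega(1)}$.
\end{assumption}

Goldreich's construction~\cite{Goldreich00} is the standard candidate; see~\cite{JLS21,DV21} for other uses of such generators.

\subsection{Biased Signs}

For $z\in[0,1/2]$, a \emph{$z$-sign} is a random $m\in\{\pm1\}$ with mean $z$. Its \emph{score} is $\xi=m/(1+mz)$. Direct calculation gives $\E\xi=0$, $|\xi|\le2$, and $\E\xi^2=1/(1-z^2)\le4/3$.

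\begin{lemma}\label{lem:score}
Let $m_1,\dots,m_\ell$ be independent $z$-signs with scores $\xi_1,\dots,\xi_\ell$. For every fixed $f:\{\pm1\}^\ell\to\mathbb R$, the expectation $\E f(m)$ is a polynomial in $z$, and $\frac{d}{dz}\E f(m)=\E\left[f(m)\sum_i\xi_i\right]$.
\end{lemma}

\begin{proof}
Differentiate $\sum_m f(m)\prod_i(1+m_iz)/2$.
\end{proof}

\subsection{Concentration}

We use Hoeffding's inequality: a sum of independent variables with ranges of lengths $\ell_i$ deviates from its mean by more than $\lambda$ with probability at most $2\exp(-2\lambda^2/\sum_i\ell_i^2)$. We also use the following case of the matrix Bernstein inequality.

\begin{theorem}[{\cite[Theorem 1.6]{Tropp12}}]\label{thm:bernstein}
Let $Y$ be a $d_1\times d_2$ matrix with independent mean-zero entries of absolute value at most $b$. Suppose that the variances in each row and in each column sum to at most $\sigma^2$. Then, for every $\lambda\ge0$,
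\[
\Pr[\|Y\|\ge\lambda]\le(d_1+d_2)\exp\left(-\frac{\lambda^2/2}{\sigma^2+b\lambda/3}\right).
\]
\end{theorem}

\section{Decryption by Set Intersection}

Our assumptions are used only to construct the following object.

\begin{definition}[Intersection Scheme]
Let $\tau\in(0,1)$. A \emph{$\tau$-intersection scheme} specifies, for each large $n$, an integer $M\in[2,n^\tau]$, reals $\theta\ge n^{-\tau}$ and $\theta_0$, and a distribution $\cE(m)$ for each $m\in\{\pm1\}^n$. A sample from $\cE(m)$ consists of a \emph{key} $X\subseteq[M]$ and nonempty \emph{ciphertexts} $S_1,\dots,S_n\subseteq[M]$. We require:
\begin{itemize}
\item (Correctness) $\Pr[X\cap S_i\neq\emptyset]=\theta_0+\theta m_i$ for all $m$ and $i$.
\item (Security) For every constant $c$, all large $n$, and all $m,m'$, no circuit of size $n^c$ distinguishes the ciphertexts of $\cE(m)$ from those of $\cE(m')$ with advantage greater than $n^{-c}$.
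\end{itemize}
\end{definition}

Correctness implies $\theta\le1/2$. To encrypt fewer than $n$ signs, we pad with ones and discard the extra ciphertexts.

\begin{lemma}\label{lem:scheme}
Under either assumption, a $\tau$-intersection scheme exists for every $\tau\in(0,1)$. Under Assumption~\ref{as:lpn}, there is one in which every key has at most $(\tau/2)\log_2n$ elements.
\end{lemma}

\begin{proof}
In both cases we take a uniform secret $x=(x_1,\dots,x_\kappa)\in\Sigma^\kappa$ and produce pad bits of the form
\[
y_i=P_i\big(f_{i,1}(x_{\ell_{i,1}}),\dots,f_{i,t}(x_{\ell_{i,t}})\big)\oplus\chi_i\qquad(i\in[n]).
\]
Here the $\chi_i$ are independent $\mathrm{Bernoulli}(\nu)$ bits. The predicates $P_i$, the maps $f_{i,h}:\Sigma\to\{0,1\}$, and the indices $\ell_{i,h}$ are public. Given this public data, $y$ will be indistinguishable from uniform by circuits of size polynomial in $n$.
\begin{itemize}
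\item Under Assumption~\ref{as:lpn}, let $\kappa=t=\lfloor(\tau/2)\log_2n\rfloor$ and $\Sigma=\F_2^t$. Let $y_i$ be the label of an LPN sample in dimension $d=t^2$. Then $P_i$ is parity, $\ell_{i,h}=h$, and $f_{i,h}$ is the inner product with the $h$th block of $a_i$. Every polynomial in $n$ is $2^{O(\sqrt d)}$, so $y$ is pseudorandom.
\item Under Assumption~\ref{as:prg}, let $\kappa=\lceil n^{\tau/2}\rceil$, $\Sigma=\{0,1\}$, and $\nu=0$. Compose the generator with itself a constant number of times to obtain $n$ output bits. The result is pseudorandom by a hybrid argument and has constant locality $t$. Each $f_{i,h}$ is the identity.
\end{itemize}

Identify $[M]$ with $([\kappa]\times\Sigma)\cup\{\bot\}$, and let $X=\{(\ell,x_\ell):\ell\in[\kappa]\}$. To encrypt $m_i$, put $b_i=(1-m_i)/2$ and draw a uniform guess $\sigma\in\{0,1\}^t$. If $P_i(\sigma)=y_i\oplus b_i$, let $S_i=[M]$. Otherwise let
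\[
S_i=\{\bot\}\cup\{(\ell_{i,h},\omega):h\in[t],\ \omega\in\Sigma,\ f_{i,h}(\omega)\neq\sigma_h\}.
\]
The ciphertexts are computed efficiently from the public data and $y\oplus b$. If $y$ were uniform, their law would not depend on $m$. This proves security.

The set $S_i$ misses $X$ exactly when $\sigma_h=f_{i,h}(x_{\ell_{i,h}})$ for all $h$ and $\chi_i\oplus b_i=1$. Hence
\[
\Pr[X\cap S_i\ne\emptyset]=1-2^{-t-1}+2^{-t-1}(1-2\nu)\,m_i .
\]
In both cases $M\le n^\tau$ and $\theta=2^{-t-1}(1-2\nu)\ge n^{-\tau}$.
\end{proof}

\section{The Hard Instance}

Fix an integer $L\ge2$ and a $\tau$-intersection scheme with $\tau=1/(100L^2)$. Set
\[
k=\lfloor n^{1/(3L+3)}\rfloor,\qquad K=k^L,\qquad D_0=1,\qquad D_j=Kk^{j+1}\quad(j\in[L]),\qquad W=LkD_L .
\]
Note that $Kk\le n^{1/3}$. Since $\tau L(3L+3)<1/20$, we have
\begin{equation}\label{eq:slack}
n^\tau\le k^{1/20},\qquad (M\log n)^L\le k^{1/20},\qquad L(4/\theta)^L\log n\le k^{1/20}.
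\end{equation}

A \emph{level-$j$ slope} is an integer $v$ with $0\le v<D_j$. We coarsen it to a level-$(j-1)$ slope by the map $\pi_j$, where $\pi_1(v)=0$ and $\pi_j(v)=\lfloor v/k\rfloor$ for $j\ge2$. Each level-$(j-1)$ slope has exactly $\Delta_j$ preimages, where
\[
\Delta_1=Kk^2,\qquad \Delta_j=k\quad(j\ge2).
\]

\subsection{The Graph}

We define layered graphs $H_0,\dots,H_L$ in which each vertex has a \emph{position} in $\Z_W$. The first layer (the \emph{inputs}) and the last layer (the \emph{outputs}) each have one vertex at every position.

The graph $H_0$ is a matching that joins input $x$ to output $x$. We call its edges \emph{base edges}. For $j\ge1$, the graph $H_j$ has \emph{hub layers} $0,\dots,k$, each with one vertex at every position. Hub layers $0$ and $k$ are its inputs and outputs. For each $i\in[k]$ and $a\in[M]$, it also contains:
\begin{itemize}
\item a new copy of $H_{j-1}$, called \emph{branch $(i,a)$};
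\item for each $x\in\Z_W$ and each level-$j$ slope $v$, a \emph{level-$j$ connector of slope $v$}, which joins vertex $x$ of hub layer $i-1$ to input $x+v$ of the branch;
\item for each $y\in\Z_W$, an edge from output $y$ of the branch to vertex $y$ of hub layer $i$.
\end{itemize}

The number of vertices satisfies $n_0=2W$ and $n_j=(k+1)W+kMn_{j-1}$. Therefore
\[
n_L\le3W(kM)^L=3LM^Lk^{3L+2}\le n .
\]
The graph $H_L$ is connected, because consecutive inputs have a common neighbor and every other vertex has a neighbor in the preceding layer. We obtain $G_n$ from $H_L$ by attaching pendant vertices until there are $n$ vertices.

A path from an input to an output of $H_L$ is \emph{monotone} if it advances one layer at every step. Such a path has $K$ base edges and $k^{L-j+1}$ level-$j$ connectors. Its total number of edges is $r_L=K+2(k+\dots+k^L)\le5K$.

\subsection{Queries and Users}

Define displacements by $d_0(0)=0$ and $d_j(v)=k\big(v+d_{j-1}(\pi_j(v))\big)$. Consider a copy of $H_j$ inside $H_L$.
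\begin{itemize}
\item A \emph{query} of this copy is a pair $q=(x,v)$ of a position and a level-$j$ slope. Its endpoints are the input $s_q$ at position $x$ and the output $t_q$ at position $x+d_j(v)$.
\item For $j\ge1$, a \emph{user} of this copy is a triple $u=(i,y,v')$ with $i\in[k]$, a position $y$, and a level-$(j-1)$ slope $v'$. For $a\in[M]$, we write $(u,a)$ for the query $(y,v')$ of branch $(i,a)$.
\item For $j\ge1$, the \emph{children} of $q=(x,v)$ are the $k$ users
\[
(i,y_i,\pi_j(v)),\qquad y_i=x+iv+(i-1)\,d_{j-1}(\pi_j(v)),\qquad i\in[k].
\]
We write $\ch(q)$ for this set, and $\pa(u)$ for the set of queries that have $u$ as a child.
\end{itemize}

Let $Q_j$ and $U_j$ be the sets of queries and users of all copies of $H_j$. The map $(u,a)$ identifies $U_j\times[M]$ with $Q_{j-1}$, and we identify $Q_0$ with the set of base edges. Each of these sets has at most $n^2$ elements, and
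\begin{equation}\label{eq:counts}
|Q_L|=WK^2k,\qquad |U_1|=WKM^{L-1}.
\end{equation}

Within a copy, the values $i$, $y_i$, and $v$ determine $x$. It follows that $|\pa(u)|=\Delta_j\le n$ for all $u\in U_j$. If $u$ is the $i$th child of $q=(x,v)$, we give the label $(u,q,a)$ to the connector of slope $v$ that enters input $y_i$ of branch $(i,a)$. Every connector receives exactly one label.

\subsection{The Weights}\label{sec:weights}

The following experiment assigns a \emph{bias} $z_q$ to every query.
\begin{enumerate}
\item For each $q\in Q_L$, draw $z_q$ independently and uniformly from $[0,1/2]$.
\item In rounds $j=L,\dots,1$, do the following independently for each $u\in U_j$:
\begin{enumerate}
\item For each $q\in\pa(u)$, draw an independent $z_q$-sign $m_{u,q}$. Let $\xi_{u,q}$ be its score.
\item Draw a key $X_u$ and ciphertexts $(S_{u,q})_{q\in\pa(u)}$ from $\cE\big((m_{u,q})_{q\in\pa(u)}\big)$.
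\item If $j\ge2$, draw $p_u$ independently and uniformly from $[0,1/2]$. If $j=1$, let $p_u=1$.
\item For each $a\in[M]$, let $z_{(u,a)}=p_u\cdot\ind[a\in X_u]$.
\end{enumerate}
\end{enumerate}
Let $R=n^3$ and $c_j(v)=k^{L-j}v(v+1)/2$. The weight vector $\bw$ is defined as follows:
\begin{itemize}
\item a base edge $q\in Q_0$ has weight $R-z_q$;
\item a level-$j$ connector with slope $v$ and label $(u,q,a)$ has weight $R+4K\big(c_j(v)+\ind[a\notin S_{u,q}]\big)$;
\item every other edge has weight $R$.
\end{itemize}
Since $c_j(v)\le D_L^2\le n^2$, all weights are integers between $R-1$ and $R+8Kn^2\le 2R$. They are determined by the ciphertexts and the biases in $Q_0$.

\subsection{Distances Reveal the Biases}

Define the \emph{gain} of a query by $g(q)=z_q$ for $q\in Q_0$, and by
\[
g(q)=\sum_{u\in\ch(q)}\ \max_{a\in S_{u,q}}g\big((u,a)\big)\qquad\text{for } q\in Q_j,\ j\ge1 .
\]

\begin{lemma}\label{lem:dist}
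For each $q\in Q_L$ there is a number $C_q$, independent of the outcome of the experiment, such that $\dist_{\bw}(s_q,t_q)=C_q-g(q)$. This distance is attained by a monotone path.
\end{lemma}

\begin{proof}
Let $q=(x,v)$ and $v_j=\lfloor v/k^{L-j}\rfloor$, so that $d_L(v)=\sum_{j=1}^Lk^{L-j+1}v_j$. Put
\[
C_q=r_LR+4K\sum_{j=1}^Lk^{L-j+1}c_j(v_j).
\]
Call a monotone path from $s_q$ \emph{straight} if all its level-$j$ connectors have slope $v_j$, for every $j$. A straight path ends at $t_q$. For each child $u$ of $q$ in turn, it chooses some $a\in[M]$, takes the connector labeled $(u,q,a)$, and traverses the query $(u,a)$ in the same manner. Call a path \emph{legal} if every connector label $(u',q',a)$ on it has $a\in S_{u',q'}$. Ciphertexts are nonempty, so straight legal paths exist. By induction on the level, their least weight is $C_q-g(q)\le C_q$. We show that every other $s_q$--$t_q$ path weighs more than $C_q$.

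A path that is not monotone has at least $r_L+2$ edges. Its weight is at least
\[
(r_L+2)(R-1)>r_LR+40K^2n^2\ge C_q .
\]

Now consider a monotone path from $s_q$ to $t_q$. The sum of its slopes is congruent to $d_L(v)$ modulo $W$. Both numbers are nonnegative and less than $\sum_jk^{L-j+1}D_j=W$, so they are equal. Let $\lambda=v+1/2$ and $\phi_j(y)=c_j(y)-\lambda y$. Then
\[
\phi_j(y)-\phi_j(y-1)=k^{L-j}y-\lambda,
\]
which is at most $-1/2$ for integers $y\le v_j$ and at least $1/2$ for integers $y>v_j$. Hence $\phi_j(y)\ge\phi_j(v_j)+1/2$ for every slope $y\ne v_j$. Sum $\phi_j(y)-\phi_j(v_j)$ over the connectors of the path. The terms involving $\lambda$ cancel. So if the path is not straight, its total cost $\sum c_j$ exceeds that of a straight path by at least $1/2$. The base edges save at most $K$, and the weight is therefore at least $C_q+2K-K$. Finally, a straight path that is not legal has weight at least $C_q+4K-K$.
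\end{proof}

\begin{lemma}\label{lem:gain}
There are numbers $A$ and $B\ge Kk^{-1/20}$, independent of the outcome of the experiment, such that with probability $1-\negl$,
\[
\left|\frac{g(q)-A}{B}-z_q\right|\le k^{-9/20}\qquad\text{for all }q\in Q_L .
\]
\end{lemma}

\begin{proof}
Let $\mu_j=\E p_u$ for $u\in U_j$, so that $\mu_1=1$ and $\mu_j=1/4$ for $j\ge2$. For $q\in Q_j$ and $u\in\ch(q)$, put
\[
Y_{u,q}=\max_{a\in S_{u,q}}z_{(u,a)}=p_u\cdot\ind[X_u\cap S_{u,q}\ne\emptyset].
\]
Given the biases in $Q_j$, the $k$ variables $(Y_{u,q})_{u\in\ch(q)}$ are independent, lie in $[0,1]$, and have mean $\mu_j(\theta_0+\theta z_q)$. By Hoeffding's inequality and a union bound, with probability $1-\negl$ we have
\[
\Big|\sum_{u\in\ch(q)}Y_{u,q}-k\mu_j(\theta_0+\theta z_q)\Big|\le\sqrt k\log n\qquad\text{for all }j\in[L],\ q\in Q_j .
\]
Assume this event. Let $A_0=\zeta_0=0$ and $B_0=1$, and define
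\[
A_j=kA_{j-1}+k\mu_j\theta_0B_{j-1},\qquad B_j=k\mu_j\theta B_{j-1},\qquad \zeta_j=\frac{\zeta_{j-1}+k^{-1/2}\log n}{\mu_j\theta}.
\]
We claim that $|g(q)-A_j-B_jz_q|\le\zeta_jB_j$ for all $q\in Q_j$. This holds for $j=0$. If it holds for $j-1$, then each maximum in the definition of $g(q)$ is within $\zeta_{j-1}B_{j-1}$ of $A_{j-1}+B_{j-1}Y_{u,q}$. Summing over the children proves it for $j$.

Take $A=A_L$ and $B=B_L$. By~\eqref{eq:slack}, we have $B\ge K(\theta/4)^L\ge Kk^{-1/20}$ and $\zeta_L\le L(4/\theta)^Lk^{-1/2}\log n\le k^{-9/20}$.
\end{proof}

\section{Lower Bound}

We need only a weak consequence of privacy. Let $\bw$ be a possible outcome of the experiment and let $u\in U_1$. Write $\bw^{-u}$ for the vector obtained by giving weight $R$ to all the base edges $(u,a)$, $a\in[M]$. We say that $\cA$ \emph{protects keys} if, for all such $\bw$ and $u$ and all events $\mathcal O$,
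\begin{equation}\label{eq:protect}
\Pr[\cA(\bw)\in\mathcal O]\le n\cdot\Pr[\cA(\bw^{-u})\in\mathcal O]+\frac1{K\sqrt k}.
\end{equation}

\begin{theorem}\label{thm:core}
Let $\cA$ be an efficient algorithm that protects keys. Draw $\bw$ as in Section~\ref{sec:weights}, let $\tdist=\cA(\bw)$, and draw $q$ uniformly from $Q_L$. Then
\[
\Pr\left[\,|\tdist(s_q,t_q)-\dist_{\bw}(s_q,t_q)|\le k^{L-1/2}\right]\le20k^{-1/4}.
\]
\end{theorem}

Fix such an algorithm. Unless stated otherwise, probabilities are over both the experiment and the coins of $\cA$.

\subsection{Tests and Correlations}

For $q\in Q_L$, the output gives the estimate $\hat z_q=(C_q-A-\tdist(s_q,t_q))/B$ of the bias $z_q$. Let $\eta=k^{-1/4}$ and $\psi(y)=y/(1+|y|)$. The function $\psi$ is continuously differentiable and increasing, with $|\psi|\le1$ and $\psi'\le1$ everywhere, and $\psi'\ge1/4$ on $[-1,1]$.

We define a \emph{test} $T_q$ for each query of positive level and a \emph{correlation} $Z_u$ for each user, from the top level down:
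\begin{align}
T_q&=\psi\big((\hat z_q-z_q)/\eta\big) &&\text{for } q\in Q_L,\nonumber\\
Z_u&=\sum_{q\in\pa(u)}\xi_{u,q}T_q &&\text{for } u\in U_j,\ j\ge1,\label{eq:Z}\\
T_{(u,a)}&=(1/2-p_u)\cdot\ind[a\in X_u]\cdot Z_u &&\text{for } u\in U_j,\ j\ge2.\label{eq:T}
\end{align}
All these variables have absolute value at most $(2n)^L$. For $q\in Q_j$, the test $T_q$ is a function of the output of $\cA$ and of the variables drawn \emph{before} round $j$. The total correlation at level $j$ is
\[
I_j=\sum_{u\in U_j}\E Z_u=\sum_{q\in Q_j}\E\Big[T_q\sum_{u\in\ch(q)}\xi_{u,q}\Big].
\]

\begin{lemma}\label{lem:top}
For a uniformly random $q\in Q_L$, we have $\Pr[\,|\hat z_q-z_q|\le\eta\,]\le4\eta\,(4+I_L/|Q_L|)$.
\end{lemma}

\begin{proof}
Fix $q$, and let $\Phi(y,z)=\E[\psi((\hat z_q-y)/\eta)\mid z_q=z]$. The output depends on $z_q$ only through the $k$ signs $m_{u,q}$. Thus $\Phi$ is a polynomial in $z$ whose coefficients are continuously differentiable in $y$. Lemma~\ref{lem:score} gives
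\[
\E\big[\partial_2\Phi(z_q,z_q)\big]=\E\Big[T_q\sum_{u\in\ch(q)}\xi_{u,q}\Big].
\]
By the properties of $\psi$,
\[
\E\big[\partial_1\Phi(z_q,z_q)\big]=-\frac1\eta\E\psi'\big((\hat z_q-z_q)/\eta\big)\le-\frac1{4\eta}\Pr[\,|\hat z_q-z_q|\le\eta\,].
\]
Since $z_q$ is uniform on $[0,1/2]$, the two left-hand sides add up to $2\big(\Phi(\frac12,\frac12)-\Phi(0,0)\big)\ge-4$. Averaging over $q$ proves the lemma.
\end{proof}

\subsection{Erasing a Key}

For a user $u$, let $\Pr_u$ and $\E_u$ refer to the experiment in which $p_u$ is set to $0$ and all other steps are unchanged. Put $N_u=\big(\sum_{q\in\pa(u)}T_q^2\big)^{1/2}$. We say that $u$ is \emph{accused} if $|Z_u|>N_u\log n+1$. The next lemma is the only place where we use the efficiency of $\cA$.

\begin{lemma}\label{lem:null}
Uniformly over all users $u$, we have $\E_uZ_u=\negl$ and $\Pr_u[u\text{ is accused}]=\negl$.
\end{lemma}

\begin{proof}
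Let $\omega$ consist of all the variables of the experiment except the key and ciphertexts of $u$. It does not include the coins of $\cA$. Since $p_u=0$, no later draw depends on this key or these ciphertexts. Their conditional law given $\omega$ is therefore $\cE\big((m_{u,q})_{q\in\pa(u)}\big)$. Let $\Pr'$ and $\E'$ refer to the experiment in which $p_u=0$ and they are instead drawn from $\cE(1,\dots,1)$. The law of $\omega$ is the same in both experiments.

Fix $\omega$. The weight vector is now an efficiently computable function of the ciphertexts of $u$ alone. Each $T_q$ with $q\in\pa(u)$ is a linear combination of the top-level tests, with polynomially bounded coefficients determined by $\omega$. The same is true of $Z_u$. Hence a circuit given these ciphertexts can run $\cA$ and compute $Z_u$ and $N_u$ to within $2^{-n}$, with the real constants hardwired to polynomially many bits. Its size is bounded by a polynomial that does not depend on $u$ or $\omega$.

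We apply security to two such circuits. The first accepts with probability $\frac12+Z_u/(2(2n)^L)$, up to an exponentially small error. The second accepts when its computed value of $|Z_u|-N_u\log n$ exceeds $1/2$. Averaging over $\omega$ gives
\[
\E_uZ_u=\E'Z_u+\negl,\qquad {\Pr}_u[u\text{ is accused}]\le{\Pr}'\big[|Z_u|>N_u\log n\big]+\negl .
\]

In the primed experiment, the signs $m_{u,q}$ affect neither the other draws nor the input of $\cA$. Condition on all other draws and on the coins of $\cA$. The tests $T_q$ in~\eqref{eq:Z} are then fixed, while the scores $\xi_{u,q}$ are independent, centered, and bounded by $2$. So $\E'Z_u=0$, and Hoeffding's inequality gives $\Pr'[|Z_u|>N_u\log n]\le2\exp(-(\log n)^2/8)$.
\end{proof}

We can now move the correlation from each level to the next.

\begin{lemma}\label{lem:transfer}
For $2\le j\le L$, we have $I_j=I_{j-1}+\negl$.
\end{lemma}

\begin{proof}
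Fix $u\in U_j$. Let $\omega$ consist of all the random draws made up to the end of round $j$, except $p_u$. It is independent of $p_u$. Given $\omega$, the variable $Z_u$ is a fixed bounded function of the output of $\cA$. Define
\[
F(p)=\E[Z_u\mid\omega,\ p_u=p].
\]
The output depends on $p$ only through the signs $m_{u',(u,a)}$ with $a\in X_u$ and $u'\in\ch((u,a))$. These are independent $p$-signs. By Lemma~\ref{lem:score}, $F$ is a polynomial and
\[
F'(p)=\E\Big[Z_u\sum_{a\in X_u}\ \sum_{u'\in\ch((u,a))}\xi_{u',(u,a)}\ \Big|\ \omega,\ p_u=p\Big].
\]
For $p$ uniform on $[0,1/2]$, integration by parts gives $\E F(p)-F(0)=\E[(1/2-p)F'(p)]$. Averaging over $\omega$ and using~\eqref{eq:T}, we get
\[
\E Z_u-\E_uZ_u=\sum_{a\in[M]}\E\Big[T_{(u,a)}\sum_{u'\in\ch((u,a))}\xi_{u',(u,a)}\Big].
\]
Sum over $u\in U_j$. The right-hand sides add up to $I_{j-1}$, and the left-hand sides add up to $I_j+\negl$ by Lemma~\ref{lem:null}.
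\end{proof}

\subsection{Bounding the Correlation at the Lowest Level}

Write $T^{(j)}=(T_q)_{q\in Q_j}$ and $Z^{(j)}=(Z_u)_{u\in U_j}$, and let $\Gamma=|Q_L|\,(Mk\log^2n)^{L-1}$.

\begin{lemma}\label{lem:norm}
With probability $1-\negl$, we have $\|T^{(1)}\|^2\le\Gamma$ and $\|Z^{(1)}\|^2\le\Delta_1\Gamma\log^2n$.
\end{lemma}

\begin{proof}
Let $\Xi_j$ be the $U_j\times Q_j$ matrix whose $(u,q)$ entry is $\xi_{u,q}$ if $u\in\ch(q)$ and zero otherwise. Given the biases in $Q_j$, its entries are independent and centered. Each row has $\Delta_j$ nonzero entries and each column has $k\le\Delta_j$. Apply Theorem~\ref{thm:bernstein} with $b=2$, $\sigma^2=4\Delta_j/3$, and $\lambda=\sqrt{\Delta_j}\log n\le\Delta_j$. This gives
\[
\Pr\big[\|\Xi_j\|\ge\sqrt{\Delta_j}\log n\big]\le2n^2\exp(-(\log n)^2/4).
\]
Assume that $\|\Xi_j\|\le\sqrt{\Delta_j}\log n$ for all $j$. This bound applies to every vector, so it does not matter that the tests depend on $\Xi_j$.

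By~\eqref{eq:Z} we have $Z^{(j)}=\Xi_jT^{(j)}$. For $j\ge2$, equation~\eqref{eq:T} then gives
\[
\|T^{(j-1)}\|^2\le M\|Z^{(j)}\|^2\le Mk\log^2n\cdot\|T^{(j)}\|^2 .
\]
Together with $\|T^{(L)}\|^2\le|Q_L|$, this proves the first bound. The second follows from $Z^{(1)}=\Xi_1T^{(1)}$.
\end{proof}

\begin{lemma}\label{lem:bottom}
$I_1\le o(|Q_L|)$.
\end{lemma}

\begin{proof}
Let $u\in U_1$ and fix the outcome of the experiment. Whether $u$ is accused is then determined by the output of $\cA$. Setting $p_u=0$ leaves this event unchanged and replaces the input $\bw$ by $\bw^{-u}$. Apply~\eqref{eq:protect}, average over the outcome, and use Lemma~\ref{lem:null} to obtain
\[
\Pr[u\text{ is accused}]\le n\cdot{\Pr}_u[u\text{ is accused}]+\frac1{K\sqrt k}\le\frac2{K\sqrt k}.
\]
So the number $J$ of accused users in $U_1$ satisfies $\E J\le2|U_1|/(K\sqrt k)$.

Each query has $k$ children, so $\sum_{u\in U_1}N_u^2=k\|T^{(1)}\|^2$. Treating the accused and the other users separately, and applying the Cauchy--Schwarz inequality to each group, we find
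\[
\sum_{u\in U_1}|Z_u|\le|U_1|+\sqrt{k|U_1|}\,\|T^{(1)}\|\log n+\sqrt J\,\|Z^{(1)}\|.
\]
Now take expectations. All variables are polynomially bounded, so the exceptional event of Lemma~\ref{lem:norm} contributes $\negl$. Using $\E\sqrt J\le\sqrt{\E J}$ and $\Delta_1=Kk^2$, we get
\[
I_1\le|U_1|+\sqrt{|U_1|\Gamma}\,\big(k^{1/2}+\sqrt2\,k^{3/4}\big)\log n+\negl .
\]
By~\eqref{eq:counts}, $|U_1|=|Q_L|\,M^{L-1}/(Kk)$, and hence $\sqrt{|U_1|\Gamma}=|Q_L|\,(M\log n)^{L-1}/k$. With~\eqref{eq:slack}, this yields
\[
I_1/|Q_L|\le k^{1/20}\big(k^{-1/2}+\sqrt2\,k^{-1/4}\big)+o(1)=o(1).\qedhere
\]
\end{proof}

\subsection{Combining the Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Lemmas~\ref{lem:transfer} and~\ref{lem:bottom} give $I_L\le o(|Q_L|)$. By Lemma~\ref{lem:top}, we therefore have $\Pr[|\hat z_q-z_q|\le\eta]\le17\eta$. Suppose that the event of Lemma~\ref{lem:gain} holds and that the estimate of $\dist_{\bw}(s_q,t_q)$ has error at most $k^{L-1/2}$. Then Lemma~\ref{lem:dist} gives
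\[
|\hat z_q-z_q|\le k^{L-1/2}/B+k^{-9/20}\le2k^{-9/20}\le\eta .
\]
The probability of such a small error is thus at most $17\eta+\negl\le20k^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:single}]
Choose $L\ge2$ with $2/(3L+3)<\gamma$, so that $n^{1/3-\gamma}\le k^{L-1}$. Build $G_n$ from the scheme of Lemma~\ref{lem:scheme}. Let $\cA_0$ be an efficient $(\eps,\delta)$-DP algorithm, and let $h=\lfloor1/\eps\rfloor\ge1/(2\eps)$. Define the efficient algorithm $\cA(\bw)=\cA_0(\rho\bw)/\rho$, with $\rho$ chosen as follows.
\begin{itemize}
\item For Theorem~\ref{thm:main}, let $\rho=h/M$. Then $\|\rho\bw-\rho\bw^{-u}\|_1\le h$. In~\eqref{eq:group}, the multiplicative factor is at most $e$ and the additive term is at most $e\,n^{-1/3}$.
\item For Theorem~\ref{thm:single}, let $\rho=h$, and use the scheme whose keys have size $\kappa\le(\tau/2)\log_2n$. The vectors $\rho\bw$ and $\rho\bw^{-u}$ are joined by $h\kappa$ single-edge steps through integer weights. In~\eqref{eq:group}, the multiplicative factor is at most $e^\kappa\le n$ and the additive term is at most $\kappa e^\kappa n^{-1/3}\le n^{\tau-1/3}$.
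\end{itemize}
Since $n^{-1/3}\le1/(Kk)$ and $e\le n^\tau\le\sqrt k$, the algorithm $\cA$ protects keys in both cases.

If the output of $\cA_0(\rho\bw)$ is $(n^{1/3-\gamma}/\eps)$-accurate, then that of $\cA(\bw)$ has error at most $2Mk^{L-1}\le k^{L-1/2}$ on every pair. By Theorem~\ref{thm:core}, this happens with probability at most $20k^{-1/4}=o(1)$ for random $\bw$. Hence it does so for some fixed $\bw$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hop}]
Use the instance of Theorem~\ref{thm:main} with $r^3\le n$ vertices and parameter $\gamma/3$, and attach pendant vertices to reach $n$. An algorithm of size polynomial in $n$ also has size polynomial in $r^3$. The preceding proof uses only the estimates for the pairs $(s_q,t_q)$ with $q\in Q_L$. By Lemma~\ref{lem:dist}, each such pair has a shortest path with at most $5K\le5r/k\le r$ edges. Its $r$-hop distance is therefore its distance, and the same proof rules out error $(r^3)^{1/3-\gamma/3}/\eps=r^{1-\gamma}/\eps$.
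\end{proof}

\section{Discussion and Open Questions}

Under either of two standard assumptions, efficient $(\eps,\delta)$-DP algorithms for APSD cannot achieve an error exponent below $1/3$, which matches the algorithms of~\cite{FLZ26,TE26}. Theorem~\ref{thm:core} shows that on our instances the error is large for almost all of the designated pairs.

Our proof gives no lower bound for unbounded algorithms, since they can break the encryption by searching over keys. It does show that any algorithm with error $n^{1/3-\Omega(1)}$ must be inefficient, unless both assumptions fail.

The lower bound also applies to pure DP, where the best published upper bound is $\tilde O(\sqrt n/\eps)$~\cite{TE26}. We do not know where the polynomial-time exponent for pure DP lies in $[1/3,1/2]$. It would also be interesting to know whether one-way functions suffice for our result. By Theorem~\ref{thm:core}, it would be enough to construct intersection schemes from them.

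\end{document}
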